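\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\Re{{\rm Re\,}}
\def\Im{{\rm Im\,}}
\def\sgn{{\rm sgn\,}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\HP}{{\rm HP}}
\newcommand{\Cov}{{\rm Cov}}

\begin{document}

\begin{center}\Large\bf
A bound on the number of non-universal eigenvalues\\ in random matrix ensembles
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For a $\beta$-ensemble on the real line with weight $e^{-V}$, we bound the
expected number of eigenvalues at which the local statistics differ from
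${\rm Sine}_\beta$ by more than $\varepsilon$. Up to constants depending only on
$\beta$ and $\varepsilon$, the bound is the number of large singular values of
the operator with kernel $(V(x)-V(y))/(x-y)$. It does not involve the number of
eigenvalues, and nothing is assumed about an equilibrium measure. For a
polynomial potential of degree $d$, with arbitrary coefficients, at most $Cd$
eigenvalues are non-universal, and this order is optimal. We also obtain a
uniform version of Bessel, or Hua--Pickrell, universality at a singularity of
the weight. The main tool is a conformal change of variable that removes the
external field from every interval avoiding a few exceptional points.
\end{abstract}

\section{Introduction}

This paper concerns $n$ real points $x_1,\dots,x_n$ with joint density
\begin{equation}\label{ens}
 \frac1{Z_n}\prod_{j=1}^n w(x_j)\prod_{i<j}|x_i-x_j|^\beta,\qquad \beta>0.
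\end{equation}
The weight $w\ge0$ is any integrable function with $0<Z_n<\infty$, and it may
depend on $n$ in any way. We call the points eigenvalues. For $\beta=2$ and
$w(x)=|x|^{2\alpha}e^{-nV(x)}$ they are the eigenvalues of the unitary ensemble
$|\det M|^{2\alpha}e^{-n\,{\rm tr}\,V(M)}dM$ studied in \cite{ADMN,KF,KV}.
The expected number of eigenvalues in a set $A$ is denoted by $\nu(A)$.

The local limits that occur below are attached to the model weights
\[
 h_{\alpha,\vartheta}(x)=|x|^{2\alpha}e^{-\pi\vartheta\,\sgn x},
 \qquad \alpha>-1/2,\quad \vartheta\in\R .
\]
Let $\theta_1,\dots,\theta_n\in(-\pi,\pi]$ have density proportional to
\begin{equation}\label{CJ}
 \prod_{i<j}|e^{i\theta_i}-e^{i\theta_j}|^\beta
 \prod_j|1-e^{i\theta_j}|^{2\alpha}e^{\vartheta(\theta_j-\pi\,\sgn\theta_j)} .
\end{equation}
The points $n\theta_j/2$ converge in law to the Hua--Pickrell process
$\HP_{\alpha,\vartheta}$, see \cite{LV}. The process $\HP_{0,0}$ is
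${\rm Sine}_\beta$ with intensity $1/\pi$. For $\beta=2$, the process
$\HP_{\alpha,0}$ is, up to scale, determinantal with the Bessel kernel
$\mathbb J^o_\alpha$ of \cite{KV}.

\medskip

Kuijlaars and Vanlessen \cite{KV} showed that this kernel appears at the origin
whenever $V$ is real analytic and the equilibrium density is positive there. They
thereby removed assumptions on the recurrence coefficients made in
\cite{ADMN,KF}. Bulk universality for $\beta=2$ goes back to \cite{PS,DKMVZ}. It
holds under weak smoothness conditions \cite{LL}, and for a fixed measure there
are sharp pointwise criteria \cite{ELS,ELW}. For general $\beta$ we refer to
\cite{BEY,Shc,BFG} in the bulk, and to \cite[Theorem 2.13]{Ria} at a singularity.
Where the equilibrium density vanishes, other limits arise \cite{CKV}.

These results start from a fixed potential or measure, or from a family
approaching one, and describe a limit at a point where the density is known to
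behave well. They do not say how much of the spectrum of a given ensemble is
universal. Our aim is to answer that question by an inequality that holds for
every $n$, with constants independent of the weight.

\medskip

Fix a metric for convergence in law of point processes in the vague topology. We
call $x\in\R$ {\em $\varepsilon$-universal of type} $(\alpha,\vartheta)$ if, for
some $\lambda>0$, the law of $\{\lambda(x_j-x)\}_j$ is at distance less than
$\varepsilon$ from $\HP_{\alpha,\vartheta}$. If no type is mentioned, it is
$(0,0)$. These points form an open set. The quantity we estimate is
\[
 \mathcal N_\varepsilon(I)=\nu\big(\{x\in I: x\mbox{ is not $\varepsilon$-universal}\}\big),
\]
the expected number of non-universal eigenvalues in $I$.

Two measures of the complexity of a potential will enter. We call $V_0$ a
{\em rational potential of degree $d$} if $V_0'$ is a real rational function with
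$d$ poles on the Riemann sphere, counted with multiplicity. For real
$V_1\in{\rm BMO}(\R)$, let $T_{V_1}$ be the bounded operator on $L^2(\R)$ with
kernel
\[
 \frac{V_1(x)-V_1(y)}{\pi(x-y)},
\]
and let $n_\delta(V_1)$ be the least rank of an operator within distance $\delta$
of $T_{V_1}$. If $T_{V_1}$ is compact, this is the number of its singular values
that exceed $\delta$. We can now state the main theorem.

\begin{theorem}\label{main}
For $\beta,\varepsilon>0$ there are $C,\delta>0$, depending only on $\beta$ and
$\varepsilon$, with the following property. Suppose that $w=e^{-V_0-V_1}$ on an
open interval $I$, where $V_0$ is a rational potential of degree $d$ and
$V_1\in{\rm BMO}(\R)$. Then, for every $n$ and whatever the weight outside $I$,
\[
 \mathcal N_\varepsilon(I)\le C\big(1+d+n_\delta(V_1)\big).
\]
\end{theorem}

\begin{corollary}\label{cor}
Fix $\beta,\varepsilon>0$.
\begin{enumerate}
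\item[\rm(a)] If $w=e^{-P}\prod_{j=1}^m|x-a_j|^{2\alpha_j}$ with $P$ a polynomial,
then $\mathcal N_\varepsilon(\R)\le C(1+\deg P+m)$, uniformly in $n$, in the
coefficients of $P$, and in the $a_j$ and $\alpha_j$.
\item[\rm(b)] If $w=e^{-V}$ on $I$, where $V\in{\rm BMO}(\R)$ lies in the
homogeneous Besov space $B^{1/p}_{p,p}(\R)$ and $0<p<\infty$, then
$\mathcal N_\varepsilon(I)\le C_p(1+\|V\|^p_{B^{1/p}_{p,p}})$.
\item[\rm(c)] Let $w=|x|^{2\alpha}e^{-nV}$ on a compact interval $I$. If
$V\in C^s(I)$, then $\mathcal N_\varepsilon(I)=O(n^{1/s})$. If $V$ is real
analytic on $I$, then $\mathcal N_\varepsilon(I)=O(\log n)$.
\end{enumerate}
\end{corollary}

Part (a) covers all multi-cut, multicritical and double scaling regimes of a
polynomial matrix model at once. In each of them only a bounded number of
eigenvalues is non-universal. The linear dependence on the degree, and on
$n_\delta$, cannot be improved; see Proposition \ref{sharp}.

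Theorem \ref{main} is deduced from a more precise statement, which locates the
possible failures and also covers the origin of the spectrum.

\begin{theorem}\label{local}
For $\beta,\varepsilon>0$, $\alpha>-1/2$ and $\vartheta\in\R$ there are
$M,\delta>0$ with the following property. Given any ensemble {\rm(\ref{ens})} and
any rational potential $V_0$ of degree $d$, there is a set $\mathcal E\subset\R$
of at most $2d$ points such that $x_0$ is $\varepsilon$-universal of type
$(\alpha,\vartheta)$ whenever it lies in a compact interval $J$ for which
\begin{enumerate}
\item[\rm(a)] $J$ contains no point of $\mathcal E$ and no pole of $V_0'$;
\item[\rm(b)] $J$ has $\nu$-mass at least $M$ on each side of $x_0$;
\item[\rm(c)] $w(x)=h_{\alpha,\vartheta}(x-x_0)\,e^{-V_0(x)+b(x)}$ on $J$, with
$\|b\|_{{\rm BMO}(J)}\le\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $V_0$ is linear, then $\mathcal E$ is empty. So for the weight
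$|x|^{2\alpha}e^{-nV(x)}$, universality at the origin needs only an interval that
holds many eigenvalues on both sides of $0$ and on which $nV$ is nearly linear.
In the proof the rescaled mean densities converge weakly as well. For type
$(0,0)$ one may therefore replace $\lambda(x_j-x_0)$ by the unfolded points
$\pi\int_{x_0}^{x_j}d\nu$.

The constants come from a compactness argument and are not effective. The theorems
do not compute $\nu$, and $\mathcal E$ may contain points where universality does
hold.
\end{remark}

\medskip

The proof has three parts. First, the Stieltjes transform of the eigenvalues is
concentrated, uniformly over all weights. For fixed analytic potentials, bounds of
this strength are due to Bourgade, Mody and Pain \cite{BMP}. We obtain them by
applying the discrete Pr\'ekopa--Leindler inequality of \cite{KL,HKS} to counting
functions; for its use on discrete log-gases in particle coordinates, see
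\cite{BKM}. Second, we cut the upper half-plane into strips along trajectories, as
in the theory of quadratic differentials \cite{Str}. Each strip yields a conformal
variable in which there is no external field, and in which the mean eigenvalue
distribution turns out to be close to the arcsine law. Third, we pass to a limit
and identify it by its loop equations. Here we rely on the characterization
theorem of Bourgade and Huang \cite{BH}, in the form proved by Riabov \cite{Ria}
for all $\beta$, $\alpha$ and $\vartheta$. The test function in Section
\ref{sec:loop} and the logarithmic average used there follow the outline in
\cite[Section 2.4]{Ria}.

Section \ref{sec:conc} contains the concentration estimates. The conformal
transformation is constructed in Section \ref{sec:conf}, and the arcsine law is
proved in Section \ref{sec:arc}. Section \ref{sec:lim} treats the scaling limit
near $x_0$. We then prove Theorem \ref{local} in Section \ref{sec:local} and
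Theorem \ref{main} in Section \ref{sec:main}. Positive constants $C,c$ may depend
on $\beta$ and, from Section \ref{sec:arc} on, on the constant $K$ in
(\ref{Ainf}). We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable and
$\C_+$ for the upper half-plane.

\section{Concentration for arbitrary weights}\label{sec:conc}

\subsection{Linear statistics}

We use the following result \cite[Theorem 1.2]{HKS}. If
$f_1,\dots,f_4:\mathbb Z^L\to[0,\infty)$ satisfy
$f_1(a)f_2(b)\le f_3(\lfloor\frac{a+b}2\rfloor)f_4(\lceil\frac{a+b}2\rceil)$
for all $a,b$, with rounding in each coordinate, then
\begin{equation}\label{PL}
 \sum f_1\sum f_2\le\sum f_3\sum f_4 .
\end{equation}

Let $\E_x$ denote expectation given $x_1=x$. The other points then have the law
(\ref{ens}) with weight $w(t)|t-x|^\beta$. Its partition function $Z_{n-1}(x)$ is
finite and continuous in $x$, because $\int|P|^\beta w$ controls the coefficients
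of a polynomial $P$ of degree less than $n$.

\begin{lemma}\label{lem:conc}
Let $f$ be a bounded $C^1$ function with $f'(s)=\int(k(s,t)-k(t,s))\,dt$, where
\[
 a_1=\iint|k|\,ds\,dt<\infty,\qquad a_2=\iint k^2\,(s-t)^2\,ds\,dt<\infty .
\]
Then $S=\sum_jf(x_j)$ satisfies, for $p\ge1$ and $x\in\R$,
\[
 \|S-\E S\|_p\le C_p(a_1+\sqrt{a_2}),\qquad |\E_xS-\E S|\le C(a_1+\sqrt{a_2}).
\]
\end{lemma}

\begin{proof}
Put $\gamma=\exp(a_1|\tau|+2a_2\tau^2/\beta)$. We show that
\begin{equation}\label{expm}
 \E e^{\tau S}\;\E e^{-\tau S}\le\gamma,\qquad
 \E_x e^{\tau S}\;\E e^{-\tau S}\le4\gamma .
\end{equation}
The lemma follows from Jensen's inequality with $\tau=\pm1/(a_1+\sqrt{a_2})$.

Both bounds are inequalities between partition functions. By truncation and weak
approximation we may replace $w(t)dt$ by a measure supported on $L$ points, one of
which is $x$. We identify an $n$-point subset $X$ of the support with its counting
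function $N_X(t)=\#(X\cap(-\infty,t])$, viewed as a vector in $\mathbb Z^L$. Let
$p(X)$ be its probability, and let $p=0$ on all other vectors.

Given $X$ and $X'$, let $X^+$ and $X^-$ have the counting functions
$\lceil(N_X+N_{X'})/2\rceil$ and $\lfloor(N_X+N_{X'})/2\rfloor$. They are obtained
by dealing out the points of $X$ and $X'$ alternately. Put $D=N_X-N_{X'}$. Then
$\bar D=N_{X^+}-N_{X^-}\in\{0,1\}$ is the parity of $D$. We claim that
\begin{equation}\label{gain}
 \log\frac{p(X^+)p(X^-)}{p(X)p(X')}
 =\frac\beta8\iint\frac{(D(s)-D(t))^2-(\bar D(s)-\bar D(t))^2}{(s-t)^2}\,ds\,dt .
\end{equation}
Indeed, $D$ and $\bar D$ jump at the same points $z_i$, by $\sigma_i=\pm1$ and
$\bar\sigma_i=\pm1$. The weights cancel, and the left side equals
$\frac\beta4\sum_{i\ne j}(\bar\sigma_i\bar\sigma_j-\sigma_i\sigma_j)\log|z_i-z_j|$.
For $\eta>0$, integration by parts gives
\[
 -\sum_{i,j}\sigma_i\sigma_j\log(|z_i-z_j|+\eta)
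 =\frac12\iint\frac{(D(s)-D(t))^2}{(|s-t|+\eta)^2}\,ds\,dt .
\]
Subtract the same identity for $\bar D$. The diagonal terms cancel, and
$\eta\to0$ gives (\ref{gain}).

Let $m=m(s,t)=(|D(s)-D(t)|-1)_+$. The numerator in (\ref{gain}) is at least $m^2$.
Since $S(X)-S(X')=-\iint k(s,t)(D(s)-D(t))\,ds\,dt$, we have
\[
 \tau\big(S(X)-S(X')\big)\le|\tau|\iint|k|(1+m)
 \le\log\gamma+\frac\beta8\iint\frac{m^2}{(s-t)^2} .
\]
Hence $p(X)e^{\tau S(X)}p(X')e^{-\tau S(X')}\le\gamma\,p(X^+)p(X^-)$, and
(\ref{PL}) gives the first bound in (\ref{expm}).

If $x\in X$, then $x\in X^+$ when $N_X(x-)+N_{X'}(x-)$ is even, and $x\in X^-$
when it is odd. We apply (\ref{PL}) separately to the four possible pairs of
parities of $N_X(x-)$ and $N_{X'}(x-)$. Adding the results gives the second bound.
\end{proof}

\subsection{The Stieltjes transform}

Put $s(z)=\sum_j(x_j-z)^{-1}$ and $S_T=\int_1^T\Re s(it)\,dt$.

\begin{lemma}\label{lem:st}
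For $z\notin\R$, $x\in\R$ and $p\ge1$,
\begin{equation}\label{st}
 \|s(z)-\E s(z)\|_p\le\frac{C_p}{|\Im z|},\qquad
 |\E_xs(z)-\E s(z)|\le\frac C{|\Im z|} .
\end{equation}
For $\Lambda>1$ and $T=\Lambda^m$ we have, uniformly over all ensembles,
\begin{equation}\label{logvar}
 \|S_T-\E S_T\|_2\le Cm+o(m)\qquad\mbox{as $m\to\infty$,}
\end{equation}
where $C$ does not depend on $\Lambda$.
\end{lemma}

\begin{proof}
Let $P_u(t)=u/(\pi(u^2+t^2))$. By an affine change of variable it suffices to
prove (\ref{st}) for $z=i$. Let $f$ be the real or imaginary part of $1/(t-i)$ and
take $k(s,t)=f'(s)P_1(t)$. Then $a_1\le\pi$ and $a_2\le1/2$.

The statistic $S_T$ corresponds to $f(t)=\arctan t-\arctan(t/T)$, for which
$f'=\pi(P_1-P_T)$. Take $k=\sum_{j=0}^{m-1}k_j$ with
$k_j(s,t)=\pi P_{\Lambda^j}(s)P_{\Lambda^{j+1}}(t)$. Then $a_1=\pi m$. The
functions $k_j(s,t)(s-t)$ are the images of one element of $L^2(\R^2)$ under the
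powers of a unitary dilation, and these powers tend weakly to zero. Hence
$a_2=o(m^2)$.
\end{proof}

\section{Associated rational function and transformation $z\mapsto v$}\label{sec:conf}

Let $V_0$ be a rational potential of degree $d$, and put
\[
 R=V_0'/\beta,\qquad y(z)=s(z)+R(z),\qquad F(z)=\E y(z).
\]
In this section no relation between $V_0$ and $w$ is needed.

\subsection{Associated rational function}

Choose points $q_j$ with $\nu((-\infty,q_j])=j-\frac12$, and define
\[
 \tilde F(z)=R(z)+\kappa\sum_{j=1}^n\frac1{q_j-i\theta-z} .
\]
Let $\tilde\nu$ be the measure on $\R$ with the positive density
$\frac1\pi\Im\tilde F$. We take $\theta>0$ so small and $\kappa$ so close to $1$
that
\begin{equation}\label{count}
 |\tilde\nu((-\infty,x])-\nu((-\infty,x])|\le1,\qquad x\in\R .
\end{equation}
We also choose $\kappa$ so that $z\tilde F(z)$ does not tend to $0$ as
$z\to\infty$. Integration by parts and (\ref{count}) give
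\begin{equation}\label{FF}
 |\tilde F(z)-F(z)|\le\pi/\Im z,\qquad z\in\C_+ .
\end{equation}

\begin{lemma}\label{lem:zeros}
$\tilde F$ has at most $d$ zeros in $\C_+$, counted with multiplicity.
\end{lemma}

\begin{proof}
For $T>0$ the function $\tilde F+iT$ has no zeros on $\R\cup\{\infty\}$, so its
number of zeros in $\C_+$ does not depend on $T$. As $T\to\infty$, its zeros tend
to the poles of $\tilde F$, with their multiplicities. The poles in
$\C_+\cup\R\cup\{\infty\}$ are poles of $R$, so the number is at most $d$. Now let
$T\to0$ and use Hurwitz's theorem.
\end{proof}

\subsection{Transformation $z\mapsto v$}

Consider the differential equation
\begin{equation}\label{flow}
 \dot z=-1/\tilde F(z).
\end{equation}
The vector field is holomorphic away from the zeros of $\tilde F$. It vanishes at
the poles of $\tilde F$ and, by the choice of $\kappa$, at infinity. At all other
real points it points into $\C_+$. So a solution that starts at a real point,
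other than a pole, enters $\C_+$, stays there, and avoids the poles. It exists for
all positive times unless it runs into a zero of $\tilde F$.

Let $\mathcal E$ be the set of real starting points for which this happens. Near a
zero of order $m$, a primitive of $\tilde F$ is the $(m+1)$st power of a local
coordinate, so exactly $m+1$ trajectories end there. No trajectory meets $\R$
twice. Lemma \ref{lem:zeros} therefore gives
\[
 \#\mathcal E\le2d .
\]
We call a compact interval {\em admissible} if it contains no point of
$\mathcal E$ and no pole of $R$. Let
$\mathcal D=\C\setminus((-\infty,-1]\cup[1,\infty))$.

\begin{proposition}\label{prop:conf}
For every admissible interval $J$ there is a univalent map
$\varphi:\mathcal D\to\C$ with the following properties.
\begin{enumerate}
\item[\rm(a)] $\varphi$ maps $(-1,1)$ increasingly onto the interior of $J$, and
maps $\C_+$ into $\C_+$.
\item[\rm(b)] $\varphi(\mathcal D)$ contains no pole of $R$.
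\item[\rm(c)] Let $\mu$ be the measure on $(-1,1)$ given by
$\mu(A)=\tilde\nu(\varphi(A))$. Then
\begin{equation}\label{free}
 \tilde F(\varphi(v))\,\varphi'(v)=\int\frac{d\mu(t)}{t-v},\qquad v\in\C_+ .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J=[x_-,x_+]$, $W=\tilde\nu(J)$, and
$\zeta(x)=\frac1{\pi i}\int_{x_-}^x\tilde F(t)\,dt$ for $x\in J$. Since
$\Re\zeta(x)=\tilde\nu([x_-,x])$, the curve $\zeta(J)$ is a graph over $[0,W]$.
Let $\Omega$ be the open half-strip above this graph.

Define $Z(\zeta(x)+it/\pi)$ as the value at time $t\ge0$ of the solution of
(\ref{flow}) that starts at $x\in J$. Along a solution, a primitive of
$\tilde F/(\pi i)$ changes at the rate $i/\pi$. Hence $Z$ is locally the inverse
of such a primitive, so it is holomorphic in $\Omega$ with $\tilde F(Z)Z'=\pi i$.
It is injective because no trajectory meets $\R$ twice. It maps $\Omega$ into
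$\C_+$ and omits the poles of $R$.

Let $g:\C_+\to\Omega$ be the conformal map that sends $-1,1,\infty$ to
$\zeta(x_-),\zeta(x_+),\infty$. It extends to a homeomorphism of the closures. Put
$\varphi=Z\circ g$ and extend it to $\mathcal D$ by reflection. This gives (a) and
(b). The function $\Re g$ is bounded and harmonic, with boundary values
$\mu((-\infty,t])$ for $t\in\R$. It follows that
$g(v)=\frac i\pi\int\log(v-t)\,d\mu(t)+{\rm const}$. Since
$\tilde F(\varphi)\varphi'=\pi i\,g'$, we obtain (c).
\end{proof}

The right side of (\ref{free}) contains neither the external field nor the
eigenvalues outside $J$. Both have been absorbed into $\varphi$.

\section{The mean eigenvalue distribution in the $v$-plane}\label{sec:arc}

Let $J$ be admissible, with $W=\tilde\nu(J)\ge1$. We now assume that
$w=h\,e^{-V_0}$ on $J$, where
\begin{equation}\label{Ainf}
 \frac1{|B|}\int_Bh\le K\exp\Big(\frac1{|B|}\int_B\log h\Big)
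 \qquad\mbox{for all intervals $B\subset J$.}
\end{equation}
By the inequalities of H\"older and John--Nirenberg, this holds with
$K=K(\alpha,\vartheta)$ under condition (c) of Theorem \ref{local}, if $\delta$ is
small. Condition (\ref{Ainf}) implies $\|\log h\|_{{\rm BMO}(J)}\le C$. In
particular, the means of $\log h$ over nested intervals $B\subset B'$ differ by at
most $C(1+\log(|B'|/|B|))$.

\subsection{An upper bound}

Put
\[
 U(v)=\int\log|v-t|\,d\mu(t),\qquad
 U_\sigma(v)=\int\log\max(|v-t|,\sigma)\,d\mu(t).
\]

\begin{lemma}\label{lem:up}
Let $\chi$ be a smooth probability density with compact support in $(-1,1)$, let
$0<\sigma<1/2$, and let $A\subset[-1+2\sigma,1-2\sigma]$ be an interval. Then
\begin{equation}\label{up}
 \nu(\varphi(A))\le C_\chi W\sigma^{-C}
 \exp\Big(\beta\sup_AU_\sigma-\beta\int\chi U\Big).
\end{equation}
\end{lemma}

\begin{proof}
On $J$ the density of $\nu$ is $h\,e^{L}$, where
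$e^{L(x)}=n\,e^{-V_0(x)}Z_{n-1}(x)/Z_n$. Fix $t\in A$ and put $x=\varphi(t)$. The
potential $V_0$ continues analytically to $\varphi(\mathcal D)$. Let
\[
 \psi(z)=e^{-V_0(z)/\beta}\prod_{j=2}^n(z-x_j),\qquad
 \Phi(v)=\E_x\log\Big|\frac{\psi(\varphi(v))}{\psi(\varphi(i))}\Big| .
\]
The function $\Phi$ is subharmonic on $\mathcal D$, harmonic off the real line,
and symmetric under conjugation. For $x'=\varphi(t')$ we have
$e^{L(x')-L(x)}=\E_x|\psi(x')/\psi(x)|^\beta$. Jensen's inequality and integration
against $\chi(t')$ give
\begin{equation}\label{jen}
 L(x)\le\int\chi\,L\circ\varphi+\beta\Big(\Phi(t)-\int\chi\Phi\Big).
\end{equation}

We compare $\Phi$ with $U$. Put $u=\Phi-U+U(i)$. We have
$-\psi'/\psi=y-(x-z)^{-1}$ when $x_1=x$. So (\ref{st}), (\ref{FF}), (\ref{free})
and the Schwarz--Pick lemma give
\[
 |\nabla u(v)|\le\frac{C|\varphi'(v)|}{\Im\varphi(v)}\le\frac C{\Im v},
 \qquad v\in\C_+ .
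\]
Since $u(i)=0$, it follows that $|u(v)|\le C\log(4/|\Im v|)$ for non-real $v$ with
$|v|\le2$. The mean value inequality on the circle $|v-t|=\sigma$ yields
\[
 \Phi(t)\le U_\sigma(t)-U(i)+C\log(1/\sigma).
\]

Next let $m(\eta)=\int\chi(t')u(t'+i\eta)\,dt'$. As $u$ is harmonic,
\[
 |m''(\eta)|=\Big|\int\chi''(t')\,u(t'+i\eta)\,dt'\Big|\le C_\chi\log(4/\eta).
\]
Also $m(1)$ and $m'(1)$ are bounded, so $|m|\le C_\chi$ on $(0,1]$. We use
$U(t'+i\eta)\ge U(t')$ and the upper semicontinuity of $\Phi$, and let $\eta\to0$.
This gives
\[
 \int\chi\Phi\ge\int\chi U-U(i)-C_\chi .
\]

It remains to treat the first term in (\ref{jen}). By Koebe's distortion theorem,
$\varphi'/\varphi'(0)$ lies between $c\sigma^C$ and $C\sigma^{-C}$ on
$[-1+\sigma,1-\sigma]$. Let $\ell$ be the mean of $\log h$ over
$\varphi([-\frac12,\frac12])$. Then (\ref{Ainf}) and its consequences give
\[
 \int_{\varphi(A)}h\le C\sigma^{-C}\varphi'(0)e^\ell,\qquad
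 \int\chi\log\big((h\circ\varphi)\varphi'\big)\ge\ell+\log\varphi'(0)-C_\chi .
\]
The function $((he^L)\circ\varphi)\varphi'$ has integral $\nu(J)\le W+2$. By
Jensen's inequality, therefore,
\[
 \int\chi\,L\circ\varphi\le\log W-\ell-\log\varphi'(0)+C_\chi .
\]
We insert these estimates in (\ref{jen}) and integrate $he^L$ over $\varphi(A)$ to
obtain (\ref{up}).
\end{proof}

\subsection{The arcsine law}

\begin{proposition}\label{prop:arc}
Consider any sequence of ensembles and admissible intervals as above, with $\beta$
and $K$ fixed and $W\to\infty$. Then $\mu/W$ converges weakly to
$dt/(\pi\sqrt{1-t^2})$.
\end{proposition}

\begin{proof}
Let $\mu_\infty$ be a limit point on $[-1,1]$, and let $U_\infty$ be defined from
$\mu_\infty$ as $U$ is from $\mu$. By (\ref{count}) we have
$|\nu(\varphi(A))-\mu(A)|\le2$ for every interval $A$.

We first show that $\mu_\infty$ has no atom at $1$; the point $-1$ is treated in
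the same way. Suppose that $\mu_\infty(\{1\})=4m>0$. Put
$T_j=\nu(\varphi([1-2^{-j},1)))$, and let $j_1$ be the largest $j$ with
$T_j\ge2mW$. For each fixed $j$ we eventually have $T_j\ge3mW$, so $j_1\to\infty$.
For $1\le j\le j_1$, apply (\ref{up}) with a fixed $\chi$,
$A=[1-2^{-j},1-2^{-j-1}]$ and $\sigma=2^{-j-2}$. On $A$ we have
$U_\sigma\le(1-mj)W\log2$, while $\int\chi U\ge-C_\chi W$. Thus
\[
 T_j-T_{j+1}\le C_\chi W\,2^{Cj}e^{C_\chi W}2^{-\beta mjW} .
\]
If $j_0$ is fixed and large, the sum of the right side over $j\ge j_0$ tends to
zero. But $T_{j_0}-T_{j_1+1}\ge mW$, a contradiction.

Now let $t\in(-1,1)$ belong to the support of $\mu_\infty$. Apply (\ref{up}) to
$A=[t-\sigma,t+\sigma]$. The left side is bounded below by a positive multiple of
$W$. We take logarithms, divide by $W$, and let first $W\to\infty$ and then
$\sigma\to0$. This gives $U_\infty(t)\ge\int\chi U_\infty$ for every $\chi$.

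Let $\chi$ tend to the arcsine density in $L^{3/2}$. Since $U_\infty\in L^3(-1,1)$
and the logarithmic potential of the arcsine law is constant on $[-1,1]$, we get
$U_\infty(t)\ge-\log2$. This holds $\mu_\infty$-almost everywhere. So the
logarithmic energy of $\mu_\infty$ is at most $\log2$. This is the minimal energy
on $[-1,1]$, and only the arcsine law attains it.
\end{proof}

\section{Scaling limit near the origin}\label{sec:lim}

\subsection{Bounds on all scales}

Every subinterval of an admissible interval is admissible. We can therefore use
Proposition \ref{prop:arc} on all scales around $x_0$.

\begin{lemma}\label{lem:scales}
Let $J$ be admissible and satisfy {\rm(\ref{Ainf})}, with $\nu$-mass at least $M$
on each side of $x_0$. If $M$ is large, there is a change of variable
$x\mapsto\lambda(x-x_0)$ after which the following holds for $2\le r\le r_M$. Here
$r_M$ depends only on $M,\beta,K$ and tends to infinity with $M$.
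\begin{enumerate}
\item[\rm(a)] $[-r,r]\subset J$, and $R$ has no poles in $|z|\le r$.
\item[\rm(b)] $\nu([-r,0])\ge cr^{0.9}$ and $\nu([0,r])\ge cr^{0.9}$.
\item[\rm(c)] $\|y(z)\|_p\le C_p\,r^{1.1}/|\Im z|$ for $|z|\le r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $W\le2M-4$, let $J_W\subset J$ be the interval with $\tilde\nu$-mass $W/2$ on
each side of $x_0$. Let $r_\pm(W)$ be the distances from $x_0$ to its endpoints,
and let $\varphi$ be its conformal map. By Proposition \ref{prop:arc}, as
$W\to\infty$ the point $\varphi^{-1}(x_0)$ tends to $0$. For fixed $\tau\in(0,1)$,
the preimages of the endpoints of $J_{\tau W}$ tend to $\pm\sin(\pi\tau/2)$. This
is uniform over the ensembles considered.

By Koebe's theorems we can thus fix a small $\tau$, and then $W_0\ge8/\tau$, such
that for $W_0\le W\le2M-4$,
\[
 1.9\le\frac{r_+(2\tau W)}{r_+(\tau W)}\le2.1,\qquad r_-(\tau W)\le2r_+(\tau W),
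\]
and the disk $|z-x_0|\le3r_+(\tau W)$ lies in $\varphi(\{|v|<\frac12\})$. This
disk contains no pole of $R$. On it we have $|F(z)|\le CW/|\Im z|$, by (\ref{FF}),
(\ref{free}) and the distortion theorem.

Normalize so that $x_0=0$ and $r_+(\tau W_0)=1$. The radii
$r_j=r_+(2^j\tau W_0)$ then satisfy $r_j^{0.9}\le2^j\le r_j^{1.1}$. For (a) and
(c), take $j$ with $r_j\le r<r_{j+1}$ and use (\ref{st}). For (b), take $j$ with
$r_j\le r/2<r_{j+1}$ and use (\ref{count}).
\end{proof}

\subsection{The limiting entire function}

For the rest of this section we consider a sequence of ensembles that satisfy
conditions (a)--(c) of Theorem \ref{local}, with $\beta,\alpha,\vartheta$ fixed,
$M\to\infty$ and $\delta\to0$. We normalize them as in Lemma \ref{lem:scales}.

\begin{lemma}\label{lem:lim}
Along a subsequence, the eigenvalues converge in law to the zero set $\Xi$ of a
random entire function $\Psi$ with the following properties.
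\begin{enumerate}
\item[\rm(a)] $\Psi$ has order less than $2$ and only real zeros, and is a
constant multiple of a real entire function.
\item[\rm(b)] The intensity of $\Xi$ and the function $y=-\Psi'/\Psi$ satisfy
parts {\rm(b)} and {\rm(c)} of Lemma {\rm\ref{lem:scales}} for all $r\ge2$. The
first bound in {\rm(\ref{st})} and the bound {\rm(\ref{logvar})} hold with $y$ in
place of $s$.
\item[\rm(c)] Let $B=(-r,r)$, with $r$ outside a countable set. Let $m$ be the
number of zeros in $B$. Let $\Psi_B$ be $\Psi$ with these zeros divided out,
normalized by $\Psi_B(i)=1$. Given $m$ and $\Psi_B$, the zeros in $B$ have density
proportional to
\begin{equation}\label{gibbs}
 \prod_{i<j}|x_i-x_j|^\beta\prod_{j=1}^mh_{\alpha,\vartheta}(x_j)\,|\Psi_B(x_j)|^\beta .
\end{equation}
\end{enumerate}
\end{lemma}

Property (c) is a Gibbs property of the kind proved for ${\rm Sine}_\beta$ in
\cite{DHLM}.

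\begin{proof}
For each ensemble let $\Psi$ be the multiple of $e^{-V_0(z)/\beta}\prod_j(z-x_j)$
with $\Psi(i)=1$. It is analytic for $|z|\le r_M$, and $-\Psi'/\Psi=y$. We
integrate $y$ from $i$ to $ir$ and then along the circle $|z|=r$. Lemma
\ref{lem:scales}(c) gives
\[
 \big\|\log|\Psi(re^{i\theta})|\big\|_p\le C_p\,r^{1.1}(1+|\log|\sin\theta||).
\]
Since $\log|\Psi|$ is subharmonic, it follows that
\begin{equation}\label{growth}
 \big\|\log\max_{|z|\le r/2}|\Psi(z)|\big\|_p\le C_p\,r^{1.1} .
\end{equation}
So the functions $\Psi$ are tight for locally uniform convergence, and we take a
limit in law. The zeros converge by Hurwitz's theorem. The limit satisfies
(\ref{growth}) for all $r\ge2$, and hence has order at most $1.2$ almost surely.
This proves (a). By Jensen's formula and (\ref{growth}), the number of eigenvalues
in a bounded interval has bounded moments. Thus all the moments involved in (b)
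converge, and (b) follows.

Before the limit, (\ref{gibbs}) holds with $h_{\alpha,\vartheta}$ replaced by
$h_{\alpha,\vartheta}e^b$. By the John--Nirenberg inequality, this function tends
to $h_{\alpha,\vartheta}$ in $L^1(B)$ after multiplication by a constant. Choose
$r$ so that the limit almost surely has no zero at $\pm r$. Then $m$, $\Psi_B$ and
the zeros in $B$ are almost surely continuous functions of $\Psi$. The probability
law (\ref{gibbs}) is jointly continuous, in total variation, in $\Psi_B$ and in
the weight in $L^1(B)$. So it passes to the limit.
\end{proof}

By (a) and Hadamard's theorem, the limit has the form
\begin{equation}\label{nev}
 y(z)=a+\sum_{x\in\Xi}\Big(\frac1{x-z}-\frac x{1+x^2}\Big),\qquad
 a\in\R,\qquad\sum_{x\in\Xi}\frac1{1+x^2}<\infty .
\end{equation}
From now on $y$ and $F=\E y$ refer to this limit.

\subsection{Loop equations}\label{sec:loop}

Fix non-real $u_1,\dots,u_q$, with $q\ge0$. Put $G=\prod_ly(u_l)$ and
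$G_l=\prod_{k\ne l}y(u_k)$, and define
\begin{align*}
 Q_G(z)={}&\E\Big[\Big(y(z)^2+\frac{2-\beta}\beta y'(z)-\frac{4\alpha}\beta\frac{y(z)}z\Big)G\Big]\\
 &+\frac2\beta\sum_{l=1}^q\E\Big[G_l\,\frac\partial{\partial u_l}
 \Big(\frac{y(z)-y(u_l)}{z-u_l}+\frac{y(u_l)}z\Big)\Big].
\end{align*}

\begin{lemma}\label{lem:loop}
After a deterministic dilation of $\Xi$, there is $\vartheta'\in\R$ such that, for
all $G$ and all non-real $z$,
\begin{equation}\label{loop}
 Q_G(z)=\Big(-1+\frac{4\vartheta'}{\beta z}\Big)\E G .
\end{equation}
\end{lemma}

\begin{proof}
{\em Step 1: $zQ_G(z)$ is entire.} Take $B=(-r,r)$ as in Lemma \ref{lem:lim}(c).
Write $y=s_B+Y$, where $s_B$ is the sum of $(x_j-z)^{-1}$ over the zeros in $B$
and $Y=-\Psi_B'/\Psi_B$. The function $Y$ is analytic in $|z|<r$. For $r'<r$ we
have $\|Y(z)\|_p=O(1/|\Im z|)$ on $|z|=r'$. Cauchy's formula for $(r'^2-z^2)Y(z)$
then shows that the maximum of $|Y|$ on any smaller disk has moments of all
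orders.

Let $\chi$ be smooth with compact support in $B$ and equal to $1$ on $[-r/2,r/2]$.
For non-real $z$ with $|z|<r/2$, put $f(x)=\chi(x)x/(x-z)$. The product
$fh_{\alpha,\vartheta}$ is absolutely continuous. Integration by parts in
(\ref{gibbs}) gives
\begin{equation}\label{ibp}
 \E\Big[\Delta\,G+\sum_jf(x_j)\frac{\partial G}{\partial x_j}\Big]=0,
\end{equation}
where
\[
 \Delta=\sum_jf'(x_j)+\beta\sum_{i<j}\frac{f(x_i)-f(x_j)}{x_i-x_j}
 +\sum_jf(x_j)\Big(\frac{2\alpha}{x_j}-\beta Y(x_j)\Big).
\]
Write $\equiv$ for equality up to a function that is analytic in $|z|<r/2$, with
maximum on smaller disks having all moments. We have $f(x)\equiv z/(x-z)$, with a
remainder that is smooth in $x$. Therefore
\begin{align*}
 \Delta&\equiv-zs_B'-\frac{\beta z}2(s_B^2-s_B')+2\alpha s_B-\beta zYs_B
 \equiv-\frac{\beta z}2\Big(y^2+\frac{2-\beta}\beta y'\Big)+2\alpha y,\\
 \sum_jf(x_j)\frac{\partial y(u)}{\partial x_j}
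 &\equiv-\sum_j\frac z{(x_j-z)(x_j-u)^2}
 \equiv-z\frac\partial{\partial u}\frac{y(z)-y(u)}{z-u} .
\end{align*}
By (\ref{ibp}), $zQ_G(z)$ extends analytically to $|z|<r/2$, and $r$ can be taken
arbitrarily large.

{\em Step 2: $zQ_G(z)$ has degree at most one.} On a large circle $|z|=r$, Lemma
\ref{lem:lim}(b) gives $|Q_G(z)|=O(r^{2.2}/|\Im z|^2)$. On this circle
$|1-z^2/r^2|=2|\Im z|/r$. The maximum principle for $(1-z^2/r^2)^2zQ_G(z)$ shows
that $zQ_G(z)=O(|z|^{1.2})$, and the claim follows.

{\em Step 3: the case $G=1$.} By symmetry $Q_1(z)=c_0+c_1/z$ with real $c_0,c_1$.
We have $\E y(it)^2=F(it)^2+O(t^{-2})$, and $|F'(it)|\le\Im F(it)/t$ by
(\ref{nev}). Hence $F(it)^2=c_0+O(1/t)$ as $t\to\infty$. If $c_0\ge0$, this gives
$\Im F(it)=O(t^{-1/2})$. But (\ref{nev}) and Lemma \ref{lem:lim}(b) give
\[
 \Im F(it)\ge\E\,\Xi([-t,t])/(2t)\ge ct^{-0.1} .
\]
So $c_0<0$, and a dilation makes $c_0=-1$. Then $F(\pm it)=\pm i+O(1/t)$.

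{\em Step 4: general $G$.} Let $z=\pm it$ with $t\to\infty$, and write
$\Cov(X,G)=\E XG-\E X\,\E G$. By (\ref{st}) and Cauchy's formula,
\[
 \Cov(y^2,G)=2F\,\Cov(y,G)+O(t^{-2}),\qquad
 \Cov(y',G)=O(t^{-2}),\qquad\Cov(y,G)=O(t^{-1}).
\]
The sum over $l$ in the definition of $Q_G$ is $O(t^{-2})$. Therefore
\[
 z\big(Q_G(z)-Q_1(z)\E G\big)=-2t\,\Cov(y(z),G)+O(1/t).
\]
The right side is bounded. By Step 2 the left side is thus a constant $c_G$. We
average over the two signs and integrate in $t$ to get
\[
 \Cov\Big(\int_1^T\Re y(it)\,dt,\;G\Big)=-\frac{c_G}2\log T+O(1).
\]
Take $T=\Lambda^m$ and let $m\to\infty$. Then (\ref{logvar}) gives
$|c_G|\log\Lambda\le C\|G\|_2$. As $\Lambda$ is arbitrary, $c_G=0$. This proves
(\ref{loop}) with $\vartheta'=\beta c_1/4$.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{sec:local}

We use the following characterization \cite[Theorem 2.5]{Ria}. Let $y$ be a random
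function of the form (\ref{nev}) whose values at non-real points have moments of
all orders. If (\ref{loop}) holds for all $q\ge0$ and all non-real
$z,u_1,\dots,u_q$, then $\Xi$ has the law $\HP_{\alpha,\vartheta'}$.

\begin{proof}[Proof of Theorem \ref{local}]
Let $\mathcal E$ be the set of Section \ref{sec:conf}. If the theorem fails, there
is a sequence of ensembles as in Section \ref{sec:lim} for which $x_0$ is not
$\varepsilon$-universal of type $(\alpha,\vartheta)$. By Lemmas \ref{lem:lim} and
\ref{lem:loop} and the characterization, a subsequence converges after rescaling
to a process $\Xi$ with law $\HP_{\alpha,\vartheta'}$. We reach a contradiction
once we show that $\vartheta'=\vartheta$.

To this end we apply Lemma \ref{lem:lim} a second time, to the ensembles
(\ref{CJ}) with parameters $\alpha,\vartheta'$. In the variable $x=\tan(\theta/2)$
they have the form (\ref{ens}), with weight
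\[
 h_{\alpha,\vartheta'}(x)\,e^{2\vartheta'\arctan x}(1+x^2)^{-\beta(n-1)/2-1-\alpha} .
\]
On $J=[-n^{-2/3},n^{-2/3}]$ the last two factors tend uniformly to $1$, so we can
take $V_0=0$ and $\mathcal E=\emptyset$. The points $nx_j$ converge in law to
$\Xi$, whose intensity is infinite on both half-lines. Hence the mass of $J$ on
each side of $0$ tends to infinity, and Lemma \ref{lem:lim} applies.

Its scale $\lambda$ is comparable to $n$. Otherwise one of the two limits would be
a blow-up of the other at the origin. It would then be empty, since by
(\ref{gibbs}) neither limit has a point at $0$. Properties (a) and (c) of Lemma
\ref{lem:lim} are preserved by dilations. We conclude that $\Xi$ has, in law, two
representations satisfying them, one with $h_{\alpha,\vartheta}$ and one with
$h_{\alpha,\vartheta'}$.

Choose $B$ suitable for both, and so large that $m\ge1$ with positive probability.
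Let $\Pi$ be the canonical product of genus one over the points of $\Xi$ outside
$B$. In each representation, $\Psi_B$ is a constant times $e^{az}\Pi(z)$, with a
real random $a$. Condition only on $m$ and the points outside $B$, and average
(\ref{gibbs}) over $a$. In the first representation the conditional density
becomes
\[
 \prod_{i<j}|x_i-x_j|^\beta\prod_jh_{\alpha,\vartheta}(x_j)|\Pi(x_j)|^\beta
 \cdot\phi(x_1+\dots+x_m),
\]
where $\phi$ is the Laplace transform of a positive measure. It is convex and
finite almost everywhere on $(-mr,mr)$, hence positive and continuous there. The
second representation gives the same formula with $\vartheta'$ and another such
function. So $\prod_je^{\pi(\vartheta'-\vartheta)\,\sgn x_j}$ agrees almost
everywhere on $B^m$ with a continuous function. This forces
$\vartheta'=\vartheta$.
\end{proof}

\begin{remark}
For $\alpha=\vartheta=0$ one can use $f(x)=\chi(x)/(x-z)$ in (\ref{ibp}). This
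leads directly to the bulk loop equations of \cite{BH}. For rational $\beta$,
Theorem \ref{main} therefore needs only \cite[Theorem 1.5]{BH} in place of
\cite{Ria}.
\end{remark}

\section{Proof of Theorem \ref{main}}\label{sec:main}

\subsection{The upper bound}

Let $P_\pm$ be the orthogonal projections of $L^2(\R)$ onto the Hardy spaces of
the upper and lower half-planes, and let $H_V=P_-VP_+$ be the Hankel operator with
symbol $V$. We recall three facts from \cite{Pel}. For real $V$, the norm
$\|H_V\|$ is comparable to $\|V\|_{\rm BMO}$ (Nehari, Fefferman). The distance
from $H_V$ to the operators of rank at most $k$ is attained at a Hankel operator
(Adamyan, Arov and Krein). A Hankel operator of rank at most $k$ equals $H_g$,
where $g$ is a bounded rational function of degree at most $k$ with poles in
$\C_+$ (Kronecker).

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ and $\delta_0$ be the constants of Theorem \ref{local} for type $(0,0)$.
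Put $k=n_\delta(V_1)$, which we may assume finite. The operator $T_{V_1}$ is the
commutator of $V_1$ with the Hilbert transform, so $P_-T_{V_1}P_+=-2iH_{V_1}$.
Hence there is a rational $g$ as above with $\|H_{V_1}-H_g\|\le\delta$.

The function $g+\bar g$ is real and rational on $\R$, has degree at most $2k$, and
has the same Hankel operator as $g$. Thus $b=g+\bar g-V_1$ satisfies
$\|b\|_{\rm BMO}\le C\delta$, and we choose $\delta$ so that $C\delta\le\delta_0$.
On $I$ we now have $w=e^{-\tilde V_0+b}$, where $\tilde V_0=V_0+g+\bar g$ is a
rational potential of degree at most $d+4k$.

The set $\mathcal E$ for $\tilde V_0$ and the real poles of $V_0'$ divide $I$ into
at most $3d+8k+1$ open intervals. In each of them, Theorem \ref{local} applies to
every point that has $\nu$-mass more than $M$ on both sides. The remaining points
of the interval have $\nu$-measure at most $2M$. Therefore
$\mathcal N_\varepsilon(I)\le2M(3d+8k+1)$.
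\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (a) is the case $V_1=0$. For (b), we have
$n_\delta(V)\le\delta^{-p}\|T_V\|_{S_p}^p$, where $S_p$ is the Schatten class. By
Peller's theorem \cite[Chapter 6]{Pel}, $\|T_V\|_{S_p}$ is comparable to the Besov
norm.

For (c), note that $n_\delta(V_1)=0$ if $\|V_1\|_\infty\le\delta/2$. If
$V\in C^s(I)$, we split $I$ into $O(n^{1/s})$ intervals on each of which $nV$ is
within $\delta/2$ of a polynomial of degree at most $s$. We apply Theorem
\ref{main} to each interval, with $-2\alpha\log|x|$ included in $V_0$. If $V$ is
real analytic, one polynomial of degree $O(\log n)$ suffices on all of $I$.
\end{proof}

\subsection{Sharpness}

\begin{proposition}\label{sharp}
For $\beta>0$ there is $\varepsilon_0>0$ with the following property. Let $m\ge1$
and $n\ge2m$. Let $w=e^{-AV}$ on $I=(0,m+1)$ and $w=0$ elsewhere, where
\[
 V(x)=\prod_{j=1}^m(x-j)^2\qquad\mbox{or}\qquad
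 V(x)=(1+x^2)^{-m}\prod_{j=1}^m(x-j)^2 .
\]
Then $\mathcal N_{\varepsilon_0}(I)\ge m/10$ for all large $A$.
\end{proposition}

The first potential is a polynomial of degree $2m$. For the second, $T_{AV}$ has
rank at most $2m$. So both terms in Theorem \ref{main} have the right order.

\begin{proof}
Let $A\to\infty$. With probability tending to one, all eigenvalues lie within
$A^{-1/3}$ of the points $1,\dots,m$. By Laplace's method, the occupation numbers
$k_1,\dots,k_m$ have a weight of order $A^{-e}$, with
$e=\sum_j(k_j/2+\beta k_j(k_j-1)/4)$. By strict convexity, with probability
tending to one they all equal $\lfloor n/m\rfloor$ or $\lceil n/m\rceil$, and so
they are at least $2$.

Let $B_j$ be the set of $x\in[j-\frac12,j+\frac12]$ with
$\nu([x,j+\frac12])\le\frac1{10}$. For large $A$ it has $\nu$-measure
$\frac1{10}$. Take $x\in B_j$ and $\lambda>0$, both depending on $A$, and consider
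a limit in law of $\{\lambda(x_i-x)\}_i$. If $\lambda\ge A^{1/4}$, the limit has a
point in $(0,\infty)$ with probability at most $\frac1{10}$. If
$\lambda\le A^{1/4}$, it almost surely has no simple point. The laws with one of
these two properties form a closed set that does not contain ${\rm Sine}_\beta$.
Let $\varepsilon_0$ be half the distance from ${\rm Sine}_\beta$ to this set. Then
for large $A$ no point of $\bigcup_jB_j$ is $\varepsilon_0$-universal.
\end{proof}

\end{document}
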